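\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cone}{\operatorname{cone}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}

\title{On the Longest Monotone Paths in Polytopes:\\ Klee's Problem up to a Polynomial Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Klee's monotone upper bound problem asks for the largest number $M(d,n)$ of vertices that the Simplex method can visit on a simple $d$-polytope with $n$ facets. The obvious bound is the number $U(d,n)$ of vertices allowed by the Upper Bound Theorem. It is known that this bound is not always attained, and the classical constructions miss it by a factor exponential in $d$.

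We prove that $M(d,n)\geq U(d,n)/d^{C}$ for all $d$ and $n$, where $C$ is a universal constant, and that $M(d,n)/U(d,n)\to 1$ in every fixed dimension. Thus, up to polynomial factors, the longest monotone paths on $d$-polytopes with $2d$ facets have $(2.598\ldots)^d$ vertices, compared with $2^d$ for the Klee--Minty cube. For polytopes with $n$ facets and any dimension the answer is $\phi^n$, where $\phi$ is the golden ratio.
\end{abstract}

\section{Introduction}

How many steps can the Simplex method take on a linear program of a given size? Klee and Minty \cite{KM} showed that the number can be exponential, but its rate of growth has remained undetermined. The method never returns to a vertex, so the number of vertices is an upper bound. In this paper we show that this bound is essentially the truth, for every dimension and every number of constraints.

Throughout, objective functions are maximized and $n>d\geq 2$. We study the following quantities.

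\begin{definition}
\begin{enumerate}
\item A \emph{monotone path} on a polyhedron is a path in its graph along which some linear function strictly increases. The \emph{height} of a polytope is the largest number of edges of a monotone path.
\item $M(d,n)$ is the largest number of vertices of a monotone path on a simple $d$-polytope with $n$ facets. So $M(d,n)-1$ is the largest height of such a polytope.
\item $S(d,n)$ is the largest number of vertices of a \emph{shadow}, that is, a linear image in the plane, of such a polytope.
\item $U(d,n)$ is the largest number of vertices of a $d$-polytope with $n$ facets.
\end{enumerate}
\end{definition}

By McMullen's Upper Bound Theorem \cite{McM}, the last maximum is attained by the duals of cyclic polytopes, and
\begin{equation}\label{ubt}
U(d,n)=\binom{n-\lceil d/2\rceil}{\lfloor d/2\rfloor}+\binom{n-\lfloor d/2\rfloor-1}{\lceil d/2\rceil-1}.
\end{equation}

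The \emph{monotone upper bound problem}, which goes back to Klee \cite{Klee} in 1965, asks for $M(d,n)$ and for its relation to $U(d,n)$; see also \cite{AZ,PZ}. The two numbers agree for $d\leq 3$ \cite{Klee}, for $n\leq d+2$ by work of G\"artner, Solymosi, Tschirschnitz, Valtr and Welzl \cite{GSTVW}, and for $d=4$ by work of Pfeifle \cite{Pf}. Pfeifle and Ziegler \cite{PZ} then found that $M(6,9)<U(6,9)=30$. Our starting point was the paper of Blanchard, De Loera and Louveaux \cite{BDL}, who recall the problem and estimate the height of several families of combinatorial polytopes.

In general dimension the standard lower bounds come from the deformed products of Klee and Minty \cite{KM} and of Amenta and Ziegler \cite{AZ}. Products have too few vertices to approach \eqref{ubt}. For $d=2m$, a product of $m$ polygons has at most $(n/m)^m$ vertices, while $U(d,n)\sim n^m/m!$ for large $n$. For $n=2d$, a product of segments and polygons has at most $2^d$ vertices, while $U(d,2d)$ grows like $(2.598\ldots)^d$. As far as we know, the gap between the known upper and lower bounds was exponential in $d$ in both ranges.

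\subsection*{Our results}

Our main theorem, proved in Section \ref{all}, determines $M(d,n)$ up to a polynomial in the dimension.

\begin{theorem}\label{main}
There is a universal constant $C$ such that, for all $n>d\geq2$,
\[
\frac{U(d,n)}{d^{C}}\leq M(d,n)\leq U(d,n).
\]
\end{theorem}

This gives the exact exponential growth rates. It also shows that the longest monotone paths are exponentially longer than any path of the shadow vertex rule on a polytope with as many facets. (Shadows can themselves be exponentially large, see \cite{AZ} and the recent strengthening in \cite{BX}.)

\begin{cor}\label{rates}
Let $\phi=\frac{1+\sqrt5}{2}=1.618\ldots$
\begin{enumerate}[a)]
\item $M(d,2d)=(3\sqrt3/2)^d$ up to a factor polynomial in $d$.
\item $\max_d M(d,n)=\phi^n$ up to a factor polynomial in $n$.
\item In contrast, $\max_d S(d,n)=O\big((27/4)^{n/4}\big)=O(1.612^n)$.
\end{enumerate}
\end{cor}

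Theorem \ref{main} combines two constructions. In Section \ref{many} we treat polytopes with many facets, and there we obtain the exact asymptotics.

\begin{theorem}\label{fixed}
For all $n>d\geq 2$ we have $M(d,n)\geq \left(1-4d^2/n\right)U(d,n)$. In particular, $M(d,n)\sim U(d,n)$ as $n\to\infty$ in every fixed dimension.
\end{theorem}

This construction raises the dimension two at a time without adding inequalities. Lifting with widely separated scales is a standard way to build neighborly polytopes, see Padrol \cite{Pad}. The back-and-forth motion of the path is that of \cite{KM,AZ}, and \cite{Pf} is the closest precedent.

The second construction occupies Sections \ref{cyclic} and \ref{all}. It is strongest when $n$ is comparable to $d$.

\begin{theorem}\label{explicit}
Let $m\geq1$, $k\geq0$, $a\geq1$ and $b\geq 2$ be integers with $b^a\geq k+3$, and let $g=2a$ or $g=a(b-1)$. Then
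\[
M\big(2m+3g,\ 2m+k+4+3a(b+1)\big)\geq\binom{m+k}{m}\geq \frac12\,U(2m,2m+k).
\]
\end{theorem}

(The last inequality is meant for $k\geq1$.) With $b=2$, the theorem says that $O(\log n)$ additional dimensions and facets suffice for a monotone path with $U(d,n)/2$ vertices, when $d$ is even.

The idea is to run through the vertices of a dual cyclic polyhedron in lexicographic order, like a counter. Resetting a digit would decrease the objective. We therefore perform each reset inside a hyperplane section, on which it increases the objective. Three pencils of hyperplanes serve all the digits, and each pencil can be encoded with few inequalities by repeated folding. Counters with resets are familiar from lower bounds for pivot rules, for example \cite{FHZ}. The folding is a variant of the reflection method of Ben-Tal and Nemirovski \cite{BN} and of Kaibel and Pashkovich \cite{KP}.

We do not determine $M(d,n)$ exactly. Nor do we claim that one of the classical pivot rules follows our paths.

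\section{Monotone paths on polytopes with many facets}\label{many}

We begin with a lemma that lets us work with polyhedra that need not be bounded or simple. A vertex of a polyhedron in $\R^D$ is \emph{nondegenerate} if exactly $D$ of the defining inequalities are tight at it.

\begin{lemma}\label{normalize}
\begin{enumerate}[a)]
\item $M(d,n+1)\geq M(d,n)$ and $M(d+1,n+1)\geq M(d,n)$.
\item (Klee and Minty \cite{KM}) $M(d+1,n+2)\geq 2M(d,n)$.
\item If a polyhedron defined by $n$ inequalities in $\R^d$ has a monotone path with $L$ vertices, all nondegenerate, then $M(d,n+1)\geq L$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) For the first inequality, slightly truncate the first vertex of the path. For the second, take the wedge over a facet. It is simple and has the original polytope as a facet.

b) Let $h$ increase along a longest path of $P$, and let $H>\max_P h$. In the prism $\{(x,z):x\in P,\ h(x)\leq z\leq 2H-h(x)\}$, follow the path on the bottom facet and then its reverse on the top facet. The coordinate $z$ increases.

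c) Require the sum of all slacks to be at most a large constant. The polyhedron has a vertex, so it becomes bounded. A small generic perturbation of the right-hand sides makes it simple. Nondegenerate vertices move slightly and keep their tight inequalities, so the path survives. If there are fewer than $n+1$ facets, apply a).
\end{proof}

Define signs by $\sigma_r(j)=(-1)^j$ for odd $r$, and $\sigma_r(j)=(-1)^{\lfloor j/2\rfloor}$ for even $r$. If $j<j'<j''$ are consecutive among the integers on which $\sigma_{r+1}$ takes a given value, then
\begin{equation}\label{signs}
\sigma_r(j')=-\sigma_r(j)\qquad\text{and}\qquad j''=j+4 .
\end{equation}

Given linear forms $a_1,\dots,a_N$ and a vector $x$, let $Z(x)=\{j:a_j(x)=0\}$. For a sequence $\Gamma$ of vectors and $1\leq j\leq N$, let $\Gamma(j)$ be the subsequence of those $x$ with $Z(x)\subseteq\{1,\dots,j-1\}$.

\begin{lemma}\label{snake}
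For $r\geq0$ and $N\geq 2r+1$ there are linear forms $a_1,\dots,a_N$ on $\R^{2r+1}$ and a finite sequence $\Gamma$ of vectors with the following properties.
\begin{enumerate}[a)]
\item At each $x\in\Gamma$ all forms are nonnegative, exactly $2r$ of them vanish, and these are linearly independent. Consecutive terms $x,x'$ satisfy $|Z(x)\cap Z(x')|=2r-1$.
\item $\Gamma(j)$ consists of consecutive terms of $\Gamma$. It is nonempty for $j\geq 2r+1$, and it has at least $\binom{j-1-5r}{r}$ terms for $j\geq 5r+1$.
\item For $j<k$, the function $\sigma_r(j)\,a_k/a_j$ strictly increases along $\Gamma(j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $r=0$ take $a_j(x)=x$ and $\Gamma=(1)$. We pass from $r$ to $r+1$, with $N\geq 2r+3$. Put $c=2r+1$ and $\sigma=\sigma_{r+1}$. For a small $\epsilon>0$, define forms on $\R^{2r+1}\times\R^2$ by
\[
A_j(x,y,z)=\begin{cases}
a_j(x) & j<c,\\
\epsilon^c a_c(x)-y & j=c,\\
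\epsilon^j a_j(x)+jy-\sigma(j)z & j>c.
\end{cases}
\]
Only finitely many conditions will be imposed on $\epsilon$.

\medskip
Step 1: \emph{Lifting vectors.} For $j>c$, let $j^-$ be the largest index strictly between $c$ and $j$ with $\sigma(j^-)=\sigma(j)$, and put $\delta_j=j-j^-$. If there is no such index, put $j^-=c$ and $\delta_j=1$.

Let $x\in\Gamma(j^-)$ and consider the equations $A_l=0$ for $l\in Z(x)\cup\{j^-,j\}$. Substitute $(y,z)=\epsilon^{j^-}(y',z')$. Divide the equations with $l\in Z(x)$, $l\geq c$, by $\epsilon^l$, and the last two by $\epsilon^{j^-}$. The coefficients are now polynomials in $\epsilon$, and at $\epsilon=0$ the system is equivalent to
\[
a_l=0\quad(l\in Z(x)),\qquad \delta_j\,y'=a_{j^-},\qquad z'=\sigma(j)\,j\,y' .
\]
This system has rank $2r+2$. So for small $\epsilon$ our equations are independent and have a solution, denoted by $[j,x]$, with first component $x+O(\epsilon)$ and
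\[
y=\epsilon^{j^-}\big(a_{j^-}(x)/\delta_j+O(\epsilon)\big)>0.
\]
The equation $A_j=0$ then gives
\begin{equation}\label{slope}
\sigma(j)\,\frac zy=j+\delta_j\,\epsilon^{\,j-j^-}\left(\frac{a_j(x)}{a_{j^-}(x)}+O(\epsilon)\right).
\end{equation}

All other forms $A_l$ are positive at $[j,x]$. For $l<j^-$ the term containing $a_l(x)>0$ dominates. For $l>j^-$ with $l\neq j$, we have $A_l/y=l-\sigma(l)\sigma(j)j+O(\epsilon)$. This is positive, because $\sigma(l)=\sigma(j)$ forces $l>j$.

\medskip
Step 2: \emph{The new sequence.} Fix $x_0\in\Gamma(c)$. For each of the two signs we build a branch. Let $j_1<j_2<\cdots$ be the indices in $(c,N]$ on which $\sigma$ has that sign, and start at $[j_1,x_0]$. From $[j_t,x]$, step to $[j_{t+1},x]$. Then let $x$ run from its current position to an end of $\Gamma(j_t)$, forward if $\sigma_r(j_t)=1$ and backward otherwise. Repeat with $t+1$ in place of $t$.

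During such a run $a_{j_{t+1}}/a_{j_t}$ increases, by c). So by \eqref{slope}, $|z/y|$ strictly increases along the branch. Let $\Gamma'$ be the negative branch reversed, followed by the positive branch. Then $z/y$ strictly increases along $\Gamma'$. The two starting vectors share the zeros $Z(x_0)\cup\{c\}$, and every other step also exchanges exactly one zero. This proves a).

\medskip
Step 3: \emph{Counting.} The largest zero of $[l,x]$ is $l$. Hence $\Gamma'(j)$ consists of consecutive terms, and it is nonempty for $j\geq c+2$. By \eqref{signs}, successive runs in a branch have opposite directions. So for $t\geq2$, the run with index $l=j_{t+1}$ covers all of $\Gamma(j_{t-1})=\Gamma(l-4)$. Therefore, for $j\geq 5r+6$,
\[
|\Gamma'(j)|\geq\sum_{l=c+5}^{j-1}|\Gamma(l-4)|\geq\sum_{l=5r+6}^{j-1}\binom{l-6-5r}{r}=\binom{j-6-5r}{r+1}.
\]
This proves b).

\medskip
Step 4: \emph{Monotonicity.} Let $j<k$. We may assume $j>c$, since otherwise $\Gamma'(j)$ is empty. At a term $[l,x]$ of $\Gamma'(j)$ we have $l<j$, so
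\[
\frac{A_k}{A_j}=\psi(z/y)+O(\epsilon^{\,l-l^-+1}),\qquad\text{where}\quad \psi(u)=\frac{k-\sigma(k)u}{j-\sigma(j)u}.
\]
On $(-j,j)$ the derivative of $\psi$ has the sign of $\sigma(j)k-\sigma(k)j$, which is $\sigma(j)$. By \eqref{slope}, a step within the run with index $l$ increases $z/y$ by an amount of order $\epsilon^{\,l-l^-}$. Every other step increases it by an amount of order $1$. In both cases the error term is negligible, and c) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
We may assume $n>4d^2$. Let $m=\lfloor d/2\rfloor$, and apply Lemma \ref{snake} with $r=m$ and $N=n+1$. In the hyperplane $a_n=1$, consider the polyhedron $a_1,\dots,a_{n-1}\geq0$. After scaling, the terms of $\Gamma(n)$ are nondegenerate vertices of it. Consecutive ones are adjacent, and $\sigma_m(n)a_{n+1}$ increases along them. Lemma \ref{normalize} c) gives the first inequality below, and part b) then gives the second:
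\[
M(2m,n)\geq\binom{n-1-5m}{m},\qquad M(2m+1,n)\geq2\binom{n-3-5m}{m}.
\]
By \eqref{ubt}, $U(2m,n)\leq\binom nm$ and $U(2m+1,n)\leq2\binom nm$. In both cases
\[
\frac{M(d,n)}{U(d,n)}\geq\prod_{i=0}^{m-1}\left(1-\frac{5m+3}{n-i}\right)\geq 1-\frac{16m^2}{n}\geq1-\frac{4d^2}{n}. \qedhere
\]
\end{proof}

\section{Monotone paths on sliced cyclic polyhedra}\label{cyclic}

In this section we fix integers $m\geq1$, $k\geq0$ and $N\geq k+3$. Let $K$ be a large real number and $t_j=K^j$. In the $2m$-dimensional affine space of monic real polynomials of degree $2m$, let
\[
P=\{p:\ p(t_j)\geq0\ \text{ for } j=1,\dots,2m+k+3\}.
\]
This is an unbounded version of a dual cyclic polytope. It is simple, because any $2m$ of the constraints are independent and $p$ has at most $2m$ roots. Our objective $h(p)$ is the sum of the roots, that is, minus the coefficient of $t^{2m-1}$.

We move the roots in pairs. For $1\leq s\leq m$, an integer $l\geq 0$ and $0\leq\theta\leq1$, put
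\[
q_s(l+\theta)=\big(t-K^{2s+l}\big)\big(t-K^{2s+l-1+2\theta}\big).
\]
The two definitions at an integer argument agree. On the interval $[l,l+1]$ we call $K^{2s+l}$ the \emph{fixed} root and the other one the \emph{moving} root. No $t_j$ lies strictly between them. Therefore
\[
p_u=q_1(u_1)\cdots q_m(u_m)\in P\qquad\text{for all } u\in[0,k+3]^m .
\]
If $u_1\leq\dots\leq u_m$ are integers, then $p_u$ vanishes at $2m$ distinct points $t_j$, so it is a vertex of $P$. Raising any $u_s$ increases $h$.

To lower a coordinate we use hyperplanes. Expand $p$ in the Newton basis,
\[
p=\sum_{r=0}^{2m}y_r(p)\,\omega_r,\qquad \omega_r=(t-t_1)\cdots(t-t_r).
\]
Here $y_r(p)$ is the divided difference of $p$ at $t_1,\dots,t_{r+1}$.

\begin{lemma}\label{newton}
If $r$ is even, then $y_r(p_u)\geq0$. If $u_1=\dots=u_i=0$, then $y_r(p_u)=0$ for all $r<2i$.
\end{lemma}

\begin{proof}
List the roots of $p_u$ pair by pair, with the moving root first. The $j$-th root $\rho_j$ then satisfies $\rho_j\geq t_j$. For $r<j$ we have
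\[
(t-\rho_j)\,\omega_r=\omega_{r+1}-(\rho_j-t_{r+1})\,\omega_r,\qquad \rho_j-t_{r+1}\geq0 .
\]
By induction on $j$, the coefficient of $\omega_r$ in $(t-\rho_1)\cdots(t-\rho_j)$ is zero or has sign $(-1)^{j-r}$. This gives the first claim. The second holds because $p_u$ then vanishes at $t_1,\dots,t_{2i}$.
\end{proof}

Let $\epsilon>0$ be small and let $\kappa_0,\kappa_1,\kappa_2$ be close to $1$. For each residue $c$ modulo $3$, define the affine functions
\[
X_c=\epsilon^{m+1}+\sum_{s\equiv c}\epsilon^s\,y_{2s},\qquad
Y_c=\kappa_c\sum_{s\equiv c}\epsilon^sK^{1/2-4s}\,y_{2s-2},
\]
with sums over $1\leq s\leq m$. By Lemma \ref{newton},
\begin{equation}\label{quadrant}
X_c(p_u)>0\qquad\text{and}\qquad Y_c(p_u)\geq0 .
\end{equation}
Our three pencils of hyperplanes are
\begin{equation}\label{tau}
H_{c,l}=\{Y_c=\tau_lX_c\},\qquad \tau_l=\frac{K^{2l}-1}{1-K^{2(l-N)}},\qquad 1\leq l\leq N-1 .
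\end{equation}
The first index is read modulo $3$. The exact value of $\tau_l$ matters only in Section \ref{all}. Here we use just that $\tau_l/K^{2l}\to1$ as $K\to\infty$.

The next lemma is the key step. Inside $H_{s,l}$, the coordinate $u_{s-1}$ can be reset to zero while $h$ increases.

\begin{lemma}\label{reset}
Let $K$ be large enough, and then let $\epsilon$ and all $|\kappa_c-1|$ be small enough. Let $2\leq s\leq m$, let $u_1=\dots=u_{s-2}=0$, and fix integers
\[
2\leq l\leq u_{s+1}\leq\dots\leq u_m\leq k+2 .
\]
For each $u_{s-1}\in[0,l+1]$ there is exactly one $u_s\in(l,l+1)$ with $p_u\in H_{s,l}$. As $u_{s-1}$ decreases from $l+1$ to $0$, this point traces a polygonal curve along which $h$ strictly increases. Each of its segments lies on a line cut out by $H_{s,l}$ and $2m-2$ tight constraints of $P$.
\end{lemma}

\begin{proof}
Restrict $u_{s-1}$ to an interval $[l',l'+1]$ with $l'\in\{0,\dots,l\}$. There are finitely many cases, so we may choose the parameters for one case at a time. Put $T=K^{2s+l-1/2}$ and substitute $t=Tx$. In the variable $x$, let $\xi$ and $\rho$ be the moving roots of $q_{s-1}$ and $q_s$. Then $0<\xi\leq K^{-1/2}$, and $u_s\in(l,l+1)$ means that $K^{-1/2}<\rho<K^{3/2}$.

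The other $2m-2$ roots come from distinct points $t_j$. The monic polynomials with these roots form a plane $\Pi$, with affine coordinates $\xi+\rho$ and $\xi\rho$. On $\Pi$, the polynomial $p(Tx)$ is a fixed nonzero multiple of $(x-\xi)(x-\rho)G(x)$, where
\[
G(x)=\big(1-K^{-1/2}x\big)\prod_{i=1}^{2s-3}(x-\alpha_i)\prod_{i=1}^{2m-2s}(1-\beta_ix),
\]
with $0<\alpha_i\leq K^{-1/2}$ and $0<\beta_i\leq K^{-3/2}$. As $K\to\infty$, the coefficients $G_j$ of $G$ satisfy
\begin{equation}\label{coeffs}
\begin{aligned}
G_j&=O(K^{-1/2})\quad(j<2s-3), &\qquad G_{2s-3}&\sim1,\\
G_j&=O(K^{-2})\quad(j>2s-2), & G_{2s-2}&\sim-K^{-1/2}.
\end{aligned}
\end{equation}

Polynomials in $\Pi$ vanish at $t_1,\dots,t_{2s-4}$. So the summands of $X_s$ and $Y_s$ with index at most $s-3$ are zero on $\Pi$. Consequently, as $\epsilon\to0$ and $\kappa_s\to1$, the restriction of $\epsilon^{-s}(Y_s-\tau_lX_s)$ to $\Pi$ tends to
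\[
\ell=K^{1/2-4s}\,y_{2s-2}-\tau_l\,y_{2s}.
\]
Let $D_r$ denote the divided difference at the nodes $t_1/T,\dots,t_{r+1}/T$, so that $y_r(p)=T^{-r}D_r(p(Tx))$. The equation $\ell=0$ becomes
\begin{equation}\label{limit}
E\big((x-\xi)(x-\rho)G\big)=0,\qquad\text{where}\quad E=D_{2s-2}-\frac{\tau_l}{K^{2l}}\,K^{1/2}D_{2s}.
\end{equation}

Since $l\geq2$, all nodes involved are at most $K^{-1/2}$. Recall that $D_r(x^j)$ is zero for $j<r$, and otherwise is the complete homogeneous polynomial of degree $j-r$ in the nodes. So for $r\leq 2s$ and a polynomial $F$ of degree at most $2m$, with coefficients $F_j$,
\[
D_r(F)=F_r+O\Big(K^{-1/2}\max_{j>r}|F_j|\Big).
\]
With \eqref{coeffs} we obtain the following values.
\[
\begin{array}{c|ccc}
F & G & xG & x^2G\\ \hline
D_{2s-2}(F) & \sim-K^{-1/2} & \sim1 & O(K^{-1/2})\\
D_{2s}(F) & O(K^{-2}) & O(K^{-2}) & \sim-K^{-1/2}\\
E(F) & \sim-K^{-1/2} & \sim 1 & \sim 1
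\end{array}
\]
Equation \eqref{limit} reads $E(x^2G)-(\xi+\rho)E(xG)+\xi\rho\,E(G)=0$. For large $K$ it therefore has the form
\begin{equation}\label{line}
\xi+\rho+A\,\xi\rho=B,\qquad\text{with}\quad 0<A<1,\quad \tfrac12<B<2 .
\end{equation}
These conditions are open. So once $K\geq100$ is fixed, the true equation of $\Pi\cap H_{s,l}$ also has the form \eqref{line}, provided $\epsilon$ and $|\kappa_s-1|$ are small. In particular $\Pi\cap H_{s,l}$ is a line.

For $0<\xi\leq1/10$, the unique solution of \eqref{line} is $\rho=(B-\xi)/(1+A\xi)$. It lies in $(1/3,2)$, hence in the required range. Moreover
\[
\frac{d\rho}{d\xi}=-\frac{1+AB}{(1+A\xi)^2}<-1,
\]
because $(1+A\xi)^2\leq1+3A\xi<1+AB$. Since $h=T(\xi+\rho)+\text{const}$, the objective strictly increases as $\xi$ decreases. By the uniqueness of $u_s$, the segments for successive values of $l'$ join up.
\end{proof}

\begin{lemma}\label{counter}
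With parameters as in Lemma \ref{reset}, there is a polygonal curve of points $p_u$ along which $h$ strictly increases, and which contains at least $\binom{m+k}{m}$ vertices of $P$. Each of its segments lies on a line cut out either by $2m-1$ tight constraints of $P$, or by $2m-2$ tight constraints and one hyperplane $H_{c,l}$.
\end{lemma}

\begin{proof}
We define a motion $\mathrm{Sweep}(s,i)$ recursively. It starts with $u_1=\dots=u_s=0$ and with integers $2\leq i\leq u_{s+1}\leq\dots\leq u_m\leq k+2$. It ends with $u_s=i+1$ and all other coordinates as they were at the start.

First raise $u_s$ from $0$ to $2$. If $s=1$, go on raising it to $i+1$. If $s\geq2$, do the following for $l=2,\dots,i$ in turn, each time starting from $u_s=l$.
\begin{enumerate}
\item Perform $\mathrm{Sweep}(s-1,l)$. Now $u_{s-1}=l+1$, and all earlier coordinates are zero.
\item Raise $u_s$ to the value in $(l,l+1)$ given by Lemma \ref{reset}.
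\item Follow the curve of Lemma \ref{reset} until $u_{s-1}=0$.
\item Raise $u_s$ to $l+1$.
\end{enumerate}

The objective strictly increases throughout. Suppose that a coordinate $u_s$ is being raised within $[l,l+1]$, where $0\leq l\leq i$. The earlier coordinates are then nondecreasing integers at most $l+1$, so their roots are distinct points $t_j$ with $j<2s+l$. The later coordinates are nondecreasing integers at least $l$, so their roots are distinct points $t_j$ with $j>2s+l$. Together with the fixed root $t_{2s+l}$, this gives $2m-1$ tight constraints. The remaining segments are covered by Lemma \ref{reset}.

Finally, $\mathrm{Sweep}(m,k+2)$ passes through $p_u$ for all integers $2\leq u_1\leq\dots\leq u_m\leq k+2$. There are $\binom{m+k}{m}$ of these vertices.
\end{proof}

\section{Monotone paths in all dimensions}\label{all}

It remains to turn the curve of Lemma \ref{counter} into an edge path, using few new variables and inequalities. The rays $Y=\tau_lX$ from \eqref{tau}, for $1\leq l\leq N-1$, cut the quadrant $X,Y\geq0$ into $N$ closed \emph{sectors}. We call these rays \emph{walls}.

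\begin{lemma}\label{fold}
Let $N=b^a$, and let $g=2a$ or $g=a(b-1)$. There are a system of $a(b+1)$ homogeneous linear inequalities in $(w,z)\in\R^2\times\R^g$ and a continuous map $\zeta$ from the quadrant to $\R^g$, linear on each sector, with the following properties.
\begin{enumerate}[a)]
\item Every point $(w,\zeta(w))$ satisfies the system.
\item For each sector, some $g$ of the inequalities are tight at $(w,\zeta(w))$ for all $w$ in the sector. As equations, they determine $z$ from $w$.
\item For $w\neq0$, the number of tight inequalities at $(w,\zeta(w))$ is $g+1$ if $w$ lies on a wall, and $g$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $v(u)=(K^{-u},K^u)$. The linear isomorphism
\[
(X,Y)\mapsto(X+K^{-2N}Y,\ X+Y)
\]
takes the quadrant to $\cone(v(0),v(N))$, and the $l$-th wall to the ray through $v(l)$. We work in the new coordinates. For each constant $e$, the assignments $v(u)\mapsto v(u+e)$ and $v(u)\mapsto v(e-u)$ extend to linear maps of the plane.

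We first describe one fold. Let $L$ be a power of $b$ and $v_i=v(iL)$. Define a positively homogeneous map
\[
F:\cone(v_0,v_b)\to\cone(v_0,v_1),\qquad F(v(u))=v\big(\operatorname{dist}(u,2L\Z)\big).
\]
On $\cone(v_i,v_{i+1})$ it agrees with a linear map $F_i$, and $F(v_i)=v_{i\bmod2}$. We give two ways to write $F(w)$ as a linear function of $w$ and some new variables. Both use $b+1$ inequalities.

\emph{With two variables.} For $1\leq i\leq b-1$, let $f_i$ be the linear form with $f_i(v_i)=0$ and $f_i(v_{i+1})=1$. We have $v_{i+1}=\gamma v_i-v_{i-1}$ with $\gamma=K^L+K^{-L}$, and hence
\[
F_i(w)-F_{i-1}(w)=f_i(w)\,r_{i\bmod 2},\qquad r_0=2v_1-\gamma v_0,\quad r_1=2v_0-\gamma v_1 .
\]
So $F(w)=w+z_0r_0+z_1r_1$, where $z_e=\sum_{i\equiv e\ (2)}\max(f_i(w),0)$. Impose that $z_e$ is at least every partial sum, including the empty one, of the forms $f_i(w)$ with $i\equiv e\pmod 2$, taken in increasing order of $i$. The stated value of $z_e$ is the largest of these partial sums.

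\emph{With $b-1$ variables.} Write $w=z_0(1,0)+\sum_{i=1}^{b-1}z_iv_i+z_b(0,1)$, which determines $z_0$ and $z_b$ from $w,z_1,\dots,z_{b-1}$. Impose $z_0,\dots,z_b\geq0$, and choose the representation of $w$ by two consecutive generators. Then
\[
F(w)=z_0F_0(1,0)+\sum_{i=1}^{b-1}z_iF(v_i)+z_bF_{b-1}(0,1).
\]

In both versions the chosen values are continuous in $w$ and linear on each $\cone(v_i,v_{i+1})$. On such a cone there are as many identically tight inequalities as new variables, and they determine these variables. For $w\neq0$, exactly one more inequality is tight if $w$ lies on a ray through one of $v_1,\dots,v_{b-1}$. No further inequality is tight elsewhere, including on the rays through $v_0$ and $v_b$.

Now apply $a$ folds of the same kind, with $L=b^{a-1},\dots,b,1$, using the output of each as the input of the next. This gives a) and b). For c), let $w$ be a positive multiple of $v(u)$. If $u$ is not an integer, or if $u\in\{0,N\}$, no fold has an extra tight inequality. Otherwise there is one in the first fold for which $L$ divides $u$. All later folds then receive a point on a boundary ray, so they have none.
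\end{proof}

Over a wall, the extra tight inequality is not tight inside an adjacent sector. So the $g+1$ equations are independent, and their solution set is the line spanned by the lifted wall.

\begin{proof}[Proof of Theorem \ref{explicit}]
The second inequality follows from \eqref{ubt}. For the first, use Section \ref{cyclic} with $N=b^a$, and fix $K$ and $\epsilon$. We choose $\kappa_0,\kappa_1,\kappa_2$ so that the following holds: a point on an $f$-dimensional face of $P$, with all $X_c>0$, lies on hyperplanes from at most $f$ of the three pencils. Almost every choice works. Indeed, the functions $Y_c/(\kappa_cX_c)$ are smooth at such points and do not depend on the $\kappa_c$. Any $f+1$ of them map this part of the face to a null set of $\R^{f+1}$.

Let $w_c(p)=(X_c(p),Y_c(p))$. Let $Q$ consist of all $(p,z^0,z^1,z^2)$ such that $p\in P$ and each $(w_c(p),z^c)$ satisfies the system of Lemma \ref{fold}. It is defined by $2m+k+3+3a(b+1)$ inequalities in $2m+3g$ variables. By \eqref{quadrant}, the curve of Lemma \ref{counter} lifts to a polygonal curve in $Q$, by setting $z^c=\zeta(w_c(p))$.

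Subdivide the curve so that on each segment every $w_c(p)$ stays in one sector. By Lemma \ref{fold} b), the inequalities that are tight along a lifted segment determine $z^0,z^1,z^2$ from $p$. They also confine $p$ to a line. This is clear if $2m-1$ constraints of $P$ are tight. Otherwise $w_c(p)$ stays on a wall, and the $g+1$ equations for $z^c$ force $p\in H_{c,l}$, so Lemma \ref{counter} applies. Thus the lifted curve lies in the graph of $Q$.

The lift of a vertex of $P$ is a vertex of $Q$, and $h$ strictly increases along the curve. We obtain a monotone path on $Q$ with at least $\binom{m+k}{m}$ vertices. If $p$ lies in the relative interior of an $f$-dimensional face of $P$, then by Lemma \ref{fold} c) at most $(2m-f)+3g+f$ inequalities are tight at its lift. So all vertices of the path are nondegenerate, and Lemma \ref{normalize} c) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
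The upper bound is clear. For $n\geq8d^2$, Theorem \ref{fixed} gives $M(d,n)\geq U(d,n)/2$. It therefore suffices to prove that $M(d,n)\geq U(d,n)/n^{O(1)}$.

Let $\mu\leq\nu$ be the two numbers $\lfloor d/2\rfloor$ and $n-d$. By \eqref{ubt}, $U(d,n)\leq2\binom{\mu+\nu}{\mu}$. Put
\[
b=\lceil\nu/\mu\rceil+1,\qquad a=\lceil\log_bn\rceil .
\]
Then $2\leq b\leq3\nu/\mu$ and $n\leq b^a\leq n^2$. If $\mu<24a$, then $\binom{\mu+\nu}{\mu}\leq(eb)^{\mu}=n^{O(1)}$ and there is nothing to prove. So assume $\mu\geq24a$. Then
\[
\mu'=\mu-10a\geq\mu/2\qquad\text{and}\qquad\nu'=\nu-4ab\geq\nu/2 .
\]
We apply Theorem \ref{explicit} in one of two ways.

Case 1: $\mu=\lfloor d/2\rfloor$. Take $m=\mu'$, $k=\nu'$ and $g=2a$. The dimension is $2m+6a\leq d$. The number of facets exceeds it by $k+4+3a(b-1)\leq n-d$.

Case 2: $\mu=n-d$. Take $m=\nu'$, $k=\mu'$ and $g=a(b-1)$. The dimension is $2m+3a(b-1)\leq d$. The number of facets exceeds it by $k+4+6a\leq n-d$.

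In both cases Lemma \ref{normalize} a) gives $M(d,n)\geq\binom{\mu'+\nu'}{\mu'}$. Pass from $(\mu,\nu)$ to $(\mu',\nu')$ in unit steps. A step in the first coordinate divides the binomial coefficient by at most $1+2\nu/\mu\leq2b$. A step in the second divides it by at most $1+2\mu/\nu\leq e^{6/b}$. The total loss is at most
\[
(2b)^{10a}e^{24a}=b^{O(a)}=n^{O(1)}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{rates}]
Part a) follows from Theorem \ref{main}, \eqref{ubt} and Stirling's formula. For b), note that $\max_dU(d,n)$ is within a factor $2$ of $\max_m\binom{n-m}{m}$, and that $\sum_m\binom{n-m}{m}$ is a Fibonacci number of order $\phi^n$.

Part c) is an application of linear programming duality. A small perturbation does not decrease the number of vertices of a shadow. So we may assume that the facet normals, taken modulo the plane of functionals that defines the shadow, are vectors $\bar a_1,\dots,\bar a_n\in\R^{d-2}$ of which any $d-2$ are independent.

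The normal of an edge of the shadow is a positive combination of at most $d-1$ facet normals. It gives a positive dependence among the $\bar a_i$, so exactly $d-1$ of them are involved. Different edges give different supports, and hence different vertices of
\[
\Big\{y\geq0:\ \sum_iy_i\bar a_i=0,\ \sum_iy_i=1\Big\}.
\]
This polytope has dimension $n-d+1$ and at most $n$ facets. Thus $S(d,n)\leq\min\{U(d,n),U(n-d+1,n)\}$. One of the two dimensions is at most $(n+1)/2$. So for some $m\leq(n+1)/4$,
\[
S(d,n)\leq2\binom{n-m}{m}\leq2\cdot3^m(3/2)^{n-2m}=O\big((27/4)^{n/4}\big). \qedhere
\]
\end{proof}

The polynomial factor in Theorem \ref{main} comes from the auxiliary variables and facets, and we see no reason for it to be needed.

\begin{conj}
There is a universal constant $c>0$ such that $M(d,n)\geq c\,U(d,n)$ for all $n>d\geq2$.
\end{conj}

\end{document}
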